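\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\mc}{\mathcal}
\newcommand{\from}{\colon\thinspace}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\bgam}{\partial\Gamma}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\putinbox}[1]{\medskip\noindent\fbox{\parbox{.98\textwidth}{#1}}\medskip}

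\title{Global stability and degeneration of boundary actions on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mann, Manning and Weisman proved that small $C^0$ perturbations of the action of a hyperbolic group $\Gamma$ on $\bgam$ are semi-conjugate to that action. When $\bgam$ is a circle, this holds on the entire connected component of the action. We prove this global statement for every virtually Coxeter group whose boundary is a sphere $S^n$.

We also show that the global statement fails for some closed hyperbolic $(n+1)$--manifold groups, for every $n\ge 2$. For infinitely many hyperbolic $3$--manifolds, the boundary action can be deformed to the trivial action.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma$ be a non-elementary hyperbolic group, and let $\rho_0\in\Hom(\Gamma,\Homeo(\bgam))$ be its action on the Gromov boundary. An action $\rho$ on $\bgam$ is \emph{semi-conjugate} to $\rho_0$ if some continuous surjection $h\from\bgam\to\bgam$ satisfies $h\circ\rho(\gamma)=\rho_0(\gamma)\circ h$ for every $\gamma$. The main theorem of Mann--Manning--Weisman \cite{MMW} says that this is true of all $\rho$ near $\rho_0$. It followed results for sphere boundaries in \cite{BM,MM}. Since then, Doucha \cite{Doucha} has strengthened it to a shadowing property, and it has been carried over to relatively hyperbolic groups \cite{MMW2}, lattices in Lie groups and buildings \cite{CINS,NW}, and meandering-hyperbolic actions \cite{Kim}.

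All of these results are local. When $\bgam=S^1$ much more is true: the semi-conjugacy survives every deformation, however large \cite{Matsumoto,Mann}, \cite[Theorem 1.3]{MMW}. The proofs depend on the cyclic order of the circle. This paper asks what happens on spheres of higher dimension.

Suppose $\bgam\cong S^n$ with $n\ge1$. Let $\mc C(\Gamma)$ be the set of actions that are semi-conjugate to $\rho_0$ by a uniform limit of homeomorphisms isotopic to the identity. Such limits are cellular maps, and for $n=1$ they are the monotone maps of degree one. We say that $\Gamma$ is \emph{globally stable} if $\mc C(\Gamma)$ is the connected component of $\rho_0$ in $\Hom(\Gamma,\Homeo(\bgam))$. Our first result upgrades the local theorem to a global one.

\begin{theorem}[Global stability for Coxeter groups]\label{thm:main}
Let $\Gamma$ be a hyperbolic group with $\bgam\cong S^n$, $n\ge 1$. If $\Gamma$ contains a Coxeter group as a subgroup of finite index, then $\Gamma$ is globally stable. In particular, every action in the connected component of $\rho_0$ is semi-conjugate to $\rho_0$ by a cellular map.
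\end{theorem}

The theorem applies to all cocompact reflection groups in $\bH^{n+1}$, which exist for every $n\le 7$ (see \cite{Bugaenko}), but it does not require $\Gamma$ to be a lattice. To our knowledge these are the first globally stable groups with boundary $S^n$, $n\ge2$.

In the proof, the fixed sets of reflections take the place of the cyclic order. They cut the sphere into half-spaces, for every action in $\mc C(\Gamma)$. Using these half-spaces, we show that the semi-conjugacies for a convergent sequence of actions are equicontinuous.

\subsection{Necessity of a hypothesis}
The statement one would most like is that Theorem~\ref{thm:main} holds for all hyperbolic groups with sphere boundary. This is false. Say that the boundary action \emph{degenerates} if it is joined by a path in $\Hom(\Gamma,\Homeo(\bgam))$ to an action in which some non-elementary subgroup has a fixed point. Point stabilizers for $\rho_0$ are elementary, so the action at the end of such a path admits no equivariant map to $\rho_0$ at all.

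\begin{theorem}[Degeneration in every dimension]\label{thm:fail}
Let $n\ge2$ and let $\Gamma<\Isom(\bH^{n+1})$ be a cocompact lattice. Suppose that $n=2$, or that $\Gamma$ is arithmetic of simplest type, or that $\Gamma$ is generated by reflections. Then $\Gamma$ has a torsion-free subgroup of finite index whose boundary action degenerates.
\end{theorem}

Cocompact arithmetic lattices of simplest type exist in all dimensions. Together with Theorem~\ref{thm:main} and the circle case, this gives the following.

\begin{corollary}\label{cor:range}
Let $n\ge1$. All hyperbolic groups with boundary $S^n$ are globally stable if and only if $n=1$. For $2\le n\le 7$, global stability is not inherited by subgroups of finite index.
\end{corollary}

On $S^2$, a deformation can destroy the dynamics completely.

\begin{theorem}[Deforming to the trivial action]\label{thm:trivial}
Let $M$ be a closed hyperbolic $3$--manifold carrying a pseudo-Anosov flow without perfect fits. Then the boundary action of $\pi_1M$ is joined by a path to an action with a global fixed point. If $M$ is also an integral homology sphere, then the boundary action is joined by a path to the trivial action.
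\end{theorem}

The first assertion covers all fibered manifolds, and the second covers infinitely many manifolds (Example~\ref{ex:surgery}). The closest earlier work is that of Bowden and Mann \cite[Section 4]{BM}, who used the sphere of Cannon and Thurston \cite{CT} to produce small perturbations of $\rho_0$ that are not conjugate to it. We start from the same sphere, in the generality provided by Fenley \cite{Fenley}, and collapse it in a second way.

\subsection{Remaining questions}
We do not classify the globally stable groups. In particular, we do not know whether a torsion-free group with boundary $S^n$, $n\ge2$, can be globally stable, and we have no globally stable example for large $n$. For many boundaries other than spheres there are no deformations to consider; see Remark~\ref{rem:other}.

\subsection*{Outline}
In Section~\ref{sec:setup} we deduce from \cite{MMW} that $\mc C(\Gamma)$ is open and path connected. Section~\ref{sec:walls} develops walls and half-spaces for actions of Coxeter groups. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:degenerate}, which uses only Lemma~\ref{lem:collapse} from the earlier sections, proves Theorems~\ref{thm:trivial} and~\ref{thm:fail}.

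\section{Set-up: near-homeomorphisms}\label{sec:setup}
Write $Z=\bgam\cong S^n$ and give $Z$ a round metric $d$. We abbreviate $\rho_0(\gamma)\xi$ to $\gamma\xi$. Spaces of maps carry the uniform topology, and $\Homeo_0(Z)$ is the path component of the identity in $\Homeo(Z)$. A \emph{near-homeomorphism} is a uniform limit of homeomorphisms.

We use the following two results.

\begin{theorem}[Edwards--Kirby \cite{EK}]\label{thm:EK}
For every $\epsilon>0$ there is a $\delta>0$ such that any homeomorphism of $S^n$ within $\delta$ of the identity is joined to the identity by a path of homeomorphisms within $\epsilon$ of the identity.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.2]{MMW}}]\label{thm:MMW}
For every $\epsilon>0$, each action sufficiently close to $\rho_0$ is semi-conjugate to $\rho_0$ by a near-homeomorphism within $\epsilon$ of the identity.
\end{theorem}

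\begin{lemma}\label{lem:fibers}
Each fiber of a near-homeomorphism $h$ between $n$--spheres is a nested intersection of closed $n$--balls. In particular it is acyclic in \v Cech cohomology.
\end{lemma}
\begin{proof}
Let $\epsilon_j=3^{-j}$, and choose homeomorphisms $f_j$ with $d(f_j,h)<\epsilon_j/3$. The balls $f_j^{-1}(\overline B_{\epsilon_j}(\xi))$ are nested by the triangle inequality, and their intersection is $h^{-1}(\xi)$.
\end{proof}

\begin{lemma}[Collapsing along a path]\label{lem:collapse}
Let $\sigma$ and $\tau$ be actions of $\Gamma$ on $n$--spheres $X$ and $Y$. Let $h\from X\to Y$ be an equivariant map that is the uniform limit of homeomorphisms $f_j$. For all large $j$ there is a path of homeomorphisms $k_t\from X\to Y$, $t\in[0,1)$, with $k_0=f_j$ and $k_t\sigma k_t^{-1}\to\tau$ as $t\to1$.
\end{lemma}
\begin{proof}
The homeomorphisms $f_{i+1}f_i^{-1}$ of $Y$ converge to the identity. By Theorem~\ref{thm:EK}, for large $i$ we can join $f_i$ to $f_{i+1}$ by paths whose diameters tend to zero. Concatenating them gives a path $k_t$ that converges uniformly to $h$. For $\gamma\in\Gamma$,
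\[ d\big(k_t\sigma(\gamma)k_t^{-1},\tau(\gamma)\big)=d\big(k_t\sigma(\gamma),\tau(\gamma)k_t\big)\longrightarrow d\big(h\sigma(\gamma),\tau(\gamma)h\big)=0.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:open}
The set $\mc C(\Gamma)$ is open and path connected. Thus $\Gamma$ is globally stable if and only if $\mc C(\Gamma)$ is closed.
\end{proposition}
\begin{proof}
The set $\mc C(\Gamma)$ is invariant under conjugation by $\Homeo_0(Z)$. By Theorems~\ref{thm:EK} and~\ref{thm:MMW}, it contains an open neighborhood $\mc V$ of $\rho_0$. Let $\rho\in\mc C(\Gamma)$. Lemma~\ref{lem:collapse} gives a path of $\Homeo_0(Z)$--conjugates of $\rho$ that converges to $\rho_0$, so $\rho$ is joined to $\rho_0$ inside $\mc C(\Gamma)$. One of these conjugates lies in $\mc V$, so $\rho$ is an interior point.
\end{proof}

\begin{remark}[Other boundaries]\label{rem:other}
For this remark only, let $Z=\bgam$ be arbitrary. Suppose some reduced \v Cech class $c$ of $Z$ is nonzero on a proper closed subset $A$. This holds for the Cantor set, the Sierpi\'nski carpet and the Menger curve. Then $\Homeo(Z)$ is totally disconnected, so the component of $\rho_0$ is a point.

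Indeed, the stabilizer of a \v Cech class is an open subgroup, so any $f$ in the identity component fixes every class. If $f\ne\mathrm{id}$, choose a nonempty open set $V$ with $f(V)\cap V=\emptyset$. Choose a nonempty open set $U\subset Z-A$ with $c|_{\overline U}=0$, and $\gamma\in\Gamma$ with $\gamma(Z-U)\subset V$. The class $(\gamma^{-1})^*c$ is nonzero on $\gamma A\subset V$ and zero on $f(\gamma A)\subset Z-V$. So $f$ does not fix it, a contradiction.
\end{remark}

\section{Walls for actions of Coxeter groups}\label{sec:walls}

\putinbox{Throughout this section $W$ is a hyperbolic Coxeter group with $\partial W=Z\cong S^n$, $n\ge1$, and $\Sigma$ is its Davis complex with the Moussong metric.}

A \emph{reflection} is a conjugate of a Coxeter generator. The following facts can be found in \cite{Davis}.
\begin{enumerate}[label=(D\arabic*)]
\item The space $\Sigma$ is proper and CAT(0), and $W$ acts on it properly and cocompactly. Hence $\Sigma$ is Gromov hyperbolic with boundary $Z$. Its $1$--skeleton is the Cayley graph of $W$.
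\item The fixed set in $\Sigma$ of a reflection $r$ is its \emph{wall}. It contains no vertex, and its complement has two components, called \emph{half-spaces}, which $r$ exchanges. The family of walls is locally finite.
\item Each edge crosses exactly one wall, at its midpoint. A geodesic of the Cayley graph crosses no wall twice.
\item\label{D:cell} Each finite subgroup fixes a point of $\Sigma$, and so preserves a cell. The stabilizer of a cell acts on it as a finite Euclidean reflection group, with one vertex of the cell in each chamber.
\end{enumerate}
For a half-space $\alpha$, we write $-\alpha$ for the opposite half-space and $r_\alpha$ for the reflection. We call $\alpha$ and $r_\alpha$ \emph{essential} if $r_\alpha$ acts nontrivially on $Z$. This property is invariant under conjugation.

\subsection{Half-spaces at infinity}
Let $Z_\alpha$ be the open set of points of $Z$ that are not in the closure of $-\alpha$ in $\Sigma\cup Z$. The sets $Z_\alpha$ and $Z_{-\alpha}$ are disjoint and are exchanged by $r_\alpha$. Suppose $\xi$ lies in neither. Then there are geodesic segments from $\alpha$ to $-\alpha$ converging to $\xi$. Each meets the wall, so $r_\alpha\xi=\xi$. Therefore
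\begin{equation}\label{eq:Zsides}
Z-\Fix_Z(r_\alpha)=Z_\alpha\sqcup Z_{-\alpha}.
\end{equation}

\begin{lemma}[Separating walls]\label{lem:separate}
Let $P<W$ be a finite subgroup fixing $\xi\in Z$, and let $\eta\in Z-\{\xi\}$. There is a half-space $\alpha$ such that $\xi\in Z_\alpha$, $\eta\in Z_{-\alpha}$, and $\langle P,r_\alpha\rangle$ is finite.
\end{lemma}
\begin{proof}
Let $\ell\from\bZ\to W$ be a geodesic of the Cayley graph from $\eta$ to $\xi$. For $j\ge0$, let $\alpha_j$ be the half-space containing $\ell(j+1)$ but not $\ell(j)$, and put $r_j=r_{\alpha_j}$. The corresponding walls are distinct, and $\ell(i)\in\alpha_j$ exactly when $i>j$.

We claim that only finitely many $r_j$ fix $\eta$ or $\xi$. If $r_j$ fixes one of these points, it fixes pointwise the CAT(0) ray to that point from the midpoint of the edge $[\ell(j),\ell(j+1)]$. By the Morse lemma, this ray is within Hausdorff distance $K$ of the corresponding half of $\ell$, where $K$ is independent of $j$. So if $r_j$ fixes $\eta$, its wall passes within $K$ of $\ell(0)$. If $r_j$ fixes $\xi$, its wall passes within $K$ of $\ell(i)$ for all $i>j$. The number of walls within $K$ of a vertex is uniformly bounded, and the claim follows.

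Let $o\in\Sigma$ be fixed by $P$. Choose $j$ so that $r_j$ fixes neither $\xi$ nor $\eta$, and so that its wall misses the segment $[o,\ell(0)]$. By \eqref{eq:Zsides} we have $\xi\in Z_{\alpha_j}$ and $\eta\in Z_{-\alpha_j}$. The ray from $o$ to $\xi$ starts in $-\alpha_j$ and eventually leaves it, so it meets the wall. As $P$ fixes this ray pointwise, $\langle P,r_j\rangle$ fixes a point of $\Sigma$ and is finite.
\end{proof}

\subsection{Half-spaces for a deformed action}
Fix $\rho\in\mc C(W)$, with a semi-conjugacy $h$ that is a near-homeomorphism. To keep the two actions apart, we write $X$ for the sphere carrying $\rho$. Thus $h\from X\to Z$. Let $X^r$ denote the fixed set of $\rho(r)$.

We will use the following classical results, with \v Cech cohomology throughout.
\begin{itemize}
\item \emph{Smith's theorem} \cite[III.7]{Bredon}. An involution of a finite-dimensional $\bF_2$--acyclic compact metric space has nonempty $\bF_2$--acyclic fixed set.
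\item \emph{The Vietoris--Begle theorem.} A continuous surjection of compact metric spaces with $\bF_2$--acyclic fibers is an isomorphism on $\bF_2$--cohomology.
\item \emph{Newman's theorem} \cite[III.9]{Bredon}. A periodic homeomorphism of a connected manifold that fixes a nonempty open set pointwise is the identity.
\end{itemize}

\begin{lemma}\label{lem:sides}
There are open sets $X_\alpha\subset X$, indexed by the essential half-spaces, such that
\[ h^{-1}(Z_\alpha)\subset X_\alpha,\qquad X-X^{r_\alpha}=X_\alpha\sqcup X_{-\alpha},\qquad \rho(w)X_\alpha=X_{w\alpha}\quad(w\in W).\]
\end{lemma}
\begin{proof}
Let $r=r_\alpha$ and $A=\Fix_Z(r)$. By \eqref{eq:Zsides} and the connectedness of $Z$, the set $A$ is nonempty. Equivariance gives $X^r\subset h^{-1}(A)$. Each fiber of $h$ over $A$ is $\rho(r)$--invariant and acyclic, so by Smith's theorem it meets $X^r$ in a nonempty $\bF_2$--acyclic set. The Vietoris--Begle theorem applies to both $X^r\to A$ and $h^{-1}(A)\to A$. Hence the inclusion $X^r\subset h^{-1}(A)$ is an isomorphism on $\bF_2$--cohomology.

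By Alexander duality, the inclusion
\[ h^{-1}(Z_\alpha)\sqcup h^{-1}(Z_{-\alpha})=X-h^{-1}(A)\ \subset\ X-X^r\]
induces a bijection on components. So each component of $X-X^r$ meets exactly one of the sets $h^{-1}(Z_{\pm\alpha})$. Let $X_\alpha$ be the union of those that meet $h^{-1}(Z_\alpha)$. The three properties follow.
\end{proof}

Let $P<W$ be a finite subgroup, and let $\mc H_P$ be the set of essential half-spaces $\alpha$ with $r_\alpha\in P$. Put
\[ X^\circ=X-\bigcup_{\alpha\in\mc H_P}X^{r_\alpha}.\]
This open set is dense by Newman's theorem. We say that $w\in W$ \emph{matches} $y\in X^\circ$ if
\[ y\in X_\alpha\iff w\in\alpha\qquad\text{for all }\alpha\in\mc H_P.\]
In that case $pw$ matches $\rho(p)y$ for each $p\in P$. Since fibers of $h$ may have interior, the next statement does not follow just by pulling back from $Z$.

\begin{lemma}\label{lem:match}
Every point of $X^\circ$ is matched by some $w\in W$.
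\end{lemma}
\begin{proof}
Let $E\subset X^\circ$ be the set of matched points, and let $E'=X^\circ-E$. Both sets are open and $\rho(P)$--invariant. By Newman's theorem, some $\xi\in Z$ is fixed by no $r_\alpha$ with $\alpha\in\mc H_P$. Any $w$ close enough to $\xi$ matches the points of $h^{-1}(\xi)$, so $E\ne\emptyset$.

Suppose that $E'\ne\emptyset$. As $X=\overline E\cup\overline{E'}$ is connected, the set $J=\overline E\cap\overline{E'}$ is nonempty. It is disjoint from $X^\circ$. Choose $y\in J$ fixed by as few of the reflections $r_\alpha$, $\alpha\in\mc H_P$, as possible, and let $r$ be one of these that fixes $y$. A point near $y$ can be fixed only by those $r_\alpha$ that fix $y$. By minimality, a point of $J$ near $y$ is fixed by all of them. So $y$ has a connected, open, $\rho(r)$--invariant neighborhood $U$ with $U\cap J\subset X^r$.

Define $\iota\from U\to U$ to be the identity on $U\cap\overline E$ and $\rho(r)$ on $U\cap\overline{E'}$. This is a continuous involution. It fixes the nonempty open set $U\cap E$ pointwise, and it moves the points of the nonempty set $U\cap E'$. This contradicts Newman's theorem.
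\end{proof}

We can now transfer the usual folding maps of a Coxeter group to $X$.

\begin{lemma}[Folding]\label{lem:fold}
Suppose $\alpha_1,\dots,\alpha_l\in\mc H_P$ contain a common vertex $w_0$. Then there is a continuous retraction of $X$ onto $Q=\bigcap_i(X-X_{-\alpha_i})$ that sends each point into its own $\rho(P)$--orbit.
\end{lemma}
\begin{proof}
Let $f_i\from X\to X$ be $\rho(r_{\alpha_i})$ on $X_{-\alpha_i}$ and the identity elsewhere. It is continuous by Lemma~\ref{lem:sides}. Set $f=(f_l\circ\dots\circ f_1)^{|P|}$. This map fixes $Q$ pointwise and sends each point into its orbit. Since $Q$ is closed and $X^\circ$ is dense, it suffices to show that $f(X^\circ)\subset Q$.

Let $y\in X^\circ$ be matched by $w$. If $f_i$ moves $y$, then $w\in-\alpha_i$, and $f_i(y)$ is matched by $r_{\alpha_i}w$. This vertex is strictly closer to $w_0$ than $w$ is. To see this, take a geodesic edge path from $w_0$ to $w$, delete the edge crossing the wall, and reflect the part after it.

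As we apply the maps making up $f$, the matching vertex thus stays in $Pw$ and gets closer to $w_0$ each time the point moves. So the point moves fewer than $|P|$ times. During one of the $|P|$ rounds it does not move at all. It then lies in $Q$, and stays there.
\end{proof}

\subsection{Almost fixed points}
The following is the key step of the proof.

\begin{proposition}[Fixed points persist]\label{prop:fixed}
Let $\rho_k\in\mc C(W)$ converge to some $\rho\in\Hom(W,\Homeo(X))$. Let $P$ be a finite subgroup generated by essential reflections, and let $x\in X$ be fixed by $\rho(P)$. Then there are points $y_k\to x$ such that $y_k$ is fixed by $\rho_k(P)$ for all large $k$.
\end{proposition}
\begin{proof}
We may assume that $P$ is nontrivial. By \ref{D:cell}, $P$ acts on a cell of $\Sigma$ as a Euclidean reflection group. The $P$--orbits of the unit normals of its given generators form a root system. Choose a simple system in it \cite[1.3--1.5]{Humphreys}. This gives $\alpha_1,\dots,\alpha_m\in\mc H_P$ whose reflections $r_1,\dots,r_m$ generate $P$ and have linearly independent normals. Each orthant cut out by these $m$ hyperplanes contains a chamber of the cell stabilizer. So for every choice of signs $e_i$, the half-spaces $e_1\alpha_1,\dots,e_m\alpha_m$ contain a common vertex.

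Let $X^k_\alpha$ be the sets given by Lemma~\ref{lem:sides} for $\rho_k$. A face $F$ of the cube $[-1,1]^m$ is given by equations $t_i=e_i$, for $i$ in a subset $I_F$ of the indices. Define
\[ Q_k(F)=\bigcap_{i\in I_F}\big(X-X^k_{-e_i\alpha_i}\big).\]
If $F'\subset F$ then $Q_k(F')\subset Q_k(F)$. Lemma~\ref{lem:fold} provides retractions $f_{k,F}\from X\to Q_k(F)$ that keep each point in its $\rho_k(P)$--orbit. For each $p\in P$, the maps $\rho_k(p)$ converge uniformly to a homeomorphism fixing $x$. Hence
\begin{equation}\label{eq:small}
\text{if }\epsilon_k\to0,\text{ then the sets }f_{k,F}\big(\overline B_{\epsilon_k}(x)\big)\text{ converge to }\{x\}.
\end{equation}

For large $k$ we construct maps $\varphi_k\from[-1,1]^m\to X$ such that $\varphi_k(F)\subset Q_k(F)$ for every face $F$, and such that the images converge to $\{x\}$. Send each vertex $v$ to $f_{k,v}(x)$. Suppose $\varphi_k$ has been defined on $\partial F$, with image in a round ball $\overline B_{\epsilon_k}(x)$, where $\epsilon_k\to0$. Extend it to a map of $F$ into this ball, and compose with $f_{k,F}$. The values on $\partial F$ already lie in $Q_k(F)$, so they do not change. The new images converge to $\{x\}$ by \eqref{eq:small}. Induction on $\dim F$ completes the construction.

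Let $u_i^k\from X\to\bR$ be the distance to the fixed set of $\rho_k(r_i)$, taken with sign $\pm$ on $X^k_{\pm\alpha_i}$. The continuous function $u^k_i\circ\varphi_k$ is nonnegative on the face $t_i=1$ and nonpositive on the face $t_i=-1$. By the Poincar\'e--Miranda theorem, these $m$ functions have a common zero. Its image $y_k$ under $\varphi_k$ is fixed by $\rho_k(r_1),\dots,\rho_k(r_m)$, and $y_k\to x$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Let $W<\Gamma$ be a Coxeter subgroup of finite index, so that $\partial W=\bgam=Z$. By Proposition~\ref{prop:open}, we need to show that $\mc C(\Gamma)$ is closed.

\putinbox{We fix actions $\rho_k\in\mc C(\Gamma)$ converging to an action $\rho$, and semi-conjugacies $h_k\from X\to Z$ for $\rho_k$ that lie in the closure of $\Homeo_0(Z)$.}

The results of Section~\ref{sec:walls} apply to the restrictions of the $\rho_k$ to $W$, with these same maps $h_k$.

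\begin{lemma}\label{lem:equi}
The family $\{h_k\}$ is equicontinuous.
\end{lemma}
\begin{proof}
Suppose not. After passing to a subsequence, there are a point $x\in X$ and two sequences converging to $x$ whose images under $h_k$ converge to distinct points of $Z$.

Consider the finite subgroups of $W$ that are generated by essential reflections and that fix $x$ under $\rho$. The trivial group is one of them, and their orders are bounded. Let $P$ be a maximal one. Proposition~\ref{prop:fixed} gives points $y_k\to x$ fixed by $\rho_k(P)$. Passing to a further subsequence, we may assume that $h_k(y_k)$ converges to a point $\xi$, which is fixed by $P$. At least one of our two original sequences, say $x_k$, satisfies $h_k(x_k)\to\eta\ne\xi$.

Let $\alpha$ be the half-space given by Lemma~\ref{lem:separate} for $P$, $\xi$ and $\eta$. The reflection $r_\alpha$ moves $\xi$, so it is essential and does not belong to $P$. For large $k$ we have $h_k(y_k)\in Z_\alpha$ and $h_k(x_k)\in Z_{-\alpha}$, and therefore $y_k\in X^k_\alpha$ and $x_k\in X^k_{-\alpha}$. By Lemma~\ref{lem:sides}, a shortest arc from $y_k$ to $x_k$ contains a fixed point of $\rho_k(r_\alpha)$. These arcs converge to $x$, so $\rho(r_\alpha)x=x$. The finite group $\langle P,r_\alpha\rangle$ now contradicts the maximality of $P$.
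\end{proof}

By the Arzel\`a--Ascoli theorem, a subsequence of $h_k$ converges uniformly to a map $h$ in the closure of $\Homeo_0(Z)$. Passing to the limit in $h_k\circ\rho_k(\gamma)=\rho_0(\gamma)\circ h_k$ gives $h\circ\rho(\gamma)=\rho_0(\gamma)\circ h$ for all $\gamma\in\Gamma$. Thus $\rho\in\mc C(\Gamma)$. The map $h$ is cellular by Lemma~\ref{lem:fibers}, and Theorem~\ref{thm:main} is proved.\qed

\section{Degenerations of boundary actions}\label{sec:degenerate}

\subsection{The two-sphere}
We need the following result of Fenley. For suspension flows it is due to Cannon and Thurston \cite{CT}.

\begin{theorem}[{\cite[Theorems A, B, D and Section 4]{Fenley}}]\label{thm:Fenley}
Let $M$ be a closed hyperbolic $3$--manifold with a pseudo-Anosov flow without perfect fits, and let $\Gamma=\pi_1M$. The action of $\Gamma$ on the orbit space of the lifted flow extends to a closed disk $D$ compactifying that space. Let $\Gamma$ act on the sphere $X=\partial(D\times[-1,1])$ through the first factor. Then there is an equivariant cellular surjection $h\from X\to\bgam$.
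\end{theorem}

The map $h$ collapses the vertical intervals in $\partial D\times[-1,1]$, together with the stable leaves in one end disk and the unstable leaves in the other. A cellular surjection of $2$--spheres is a near-homeomorphism \cite[Section 25]{Daverman}, so Lemma~\ref{lem:collapse} applies to $h$.

\begin{proof}[Proof of Theorem~\ref{thm:trivial}]
Let $\sigma$ be the action on $X$. The two disks $D\times\{\pm1\}$ are invariant. Collapsing each of them to a point gives a second equivariant near-homeomorphism $X\to Y$. Here $Y$ is the suspension of the circle $\partial D$, with the suspended action $\tau_0$. By Lemma~\ref{lem:collapse}, one conjugate of $\sigma$ is joined by a path to $\rho_0$, and another is joined by a path to $\tau_0$. Conjugate the second path by a fixed homeomorphism $Y\to\bgam$ so that the two starting points agree. This joins $\rho_0$ to a conjugate of $\tau_0$, which fixes both poles.

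Now let $M$ be an integral homology sphere. It remains to join $\tau_0$ to the trivial action. Since $H^1(\Gamma;\bZ/2)=0$ and $H^2(\Gamma;\bZ)=0$, the action on $\partial D=\bR/\bZ$ preserves orientation and has zero Euler class. It therefore lifts to an action $\gamma\mapsto\tilde\gamma$ on $\bR$ that commutes with integer translations. The function $c(\gamma,\theta)=\tilde\gamma(\tilde\theta)-\tilde\theta$ does not depend on the lift $\tilde\theta$ of $\theta$. It is continuous and bounded in $\theta$, and
\[ c(\gamma\gamma',\theta)=c(\gamma,\gamma'\theta)+c(\gamma',\theta).\]
View $Y$ as the end compactification of $(\bR/\bZ)\times\bR$. The formula
\[ \tau_s(\gamma)(\theta,u)=\big(\gamma\theta,\ u+s\,c(\gamma,\theta)\big),\qquad s\in[0,1],\]
defines a path of actions on $Y$ starting at $\tau_0$.

The action $\tau_1$ preserves the function $\phi=\theta-u\in\bR/\bZ$. In the coordinates $(\phi,u)$ it is given by $(\phi,u)\mapsto(\phi,u+c(\gamma,\phi+u))$. Conjugating by $(\phi,u)\mapsto(\phi,\epsilon u)$, for $\epsilon\in(0,1]$, gives the actions
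\[ (\phi,u)\longmapsto\big(\phi,\ u+\epsilon\,c(\gamma,\phi+u/\epsilon)\big).\]
As $c(\gamma,\cdot)$ is bounded, these converge to the trivial action as $\epsilon\to0$.
\end{proof}

\begin{example}\label{ex:surgery}
The suspension flow of a pseudo-Anosov homeomorphism of a closed surface has no perfect fits \cite[proof of Corollary E]{Fenley}. So the boundary action of every fibered closed hyperbolic $3$--manifold degenerates.

Next, let $M_q$ be $1/q$ surgery on a hyperbolic fibered knot in $S^3$, such as the figure-eight knot. Each $M_q$ is an integral homology sphere. By Thurston's Dehn filling theorem, $M_q$ is hyperbolic for large $|q|$, and infinitely many distinct manifolds arise. For large $|q|$ the surgery slope also meets the degeneracy slope at least three times. Then $M_q$ carries a pseudo-Anosov flow without perfect fits; see \cite[Proposition 2.7]{BSZ} or \cite{AT}. The boundary action of $\pi_1M_q$ can therefore be deformed to the trivial action.
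\end{example}

\subsection{Higher dimensions}
To raise the dimension, we thicken the limit sphere of a hypersurface into a collar and carry out a degeneration inside the collar. The thickening is a Denjoy-type blow-up; compare the blow-ups along an orbit in \cite[Section 4]{BM} and \cite[Section 7]{NW}.

We use Brown's theorem \cite{Brown,Ancel}: for an inverse sequence of compact metric spaces whose bonding maps are near-homeomorphisms, the projections from the inverse limit are near-homeomorphisms.

\begin{proposition}[Promoting a degeneration]\label{prop:promote}
Let $\Gamma<\Isom(\bH^{n+1})$ be a torsion-free cocompact lattice, with $n\ge3$. Let $\Pi$ be a hyperplane with boundary $\Lambda$. Suppose that its stabilizer $H$ acts cocompactly on $\Pi$ and preserves each side, and that $\gamma\Lambda\cap\Lambda=\emptyset$ for all $\gamma\in\Gamma-H$. If the boundary action of $H$ on $\Lambda$ degenerates, then so does the boundary action of $\Gamma$.
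\end{proposition}
\begin{proof}
Index the translates $\Lambda_i$ of $\Lambda$ by $i\in I=\Gamma/H$. Label the two components of $Z-\Lambda_i$ as $Z_i^\pm$, so that $\gamma Z_i^\pm=Z_{\gamma i}^\pm$. The translates of $\Pi$ form a locally finite family, so $\diam\Lambda_i\to0$. Define
\[ X=\big\{(z,t)\in Z\times[-1,1]^I\ :\ t_i=\pm1\text{ whenever }z\in Z_i^\pm\big\}.\]
This is a compact metrizable space. The group $\Gamma$ acts on it by moving $z$ and permuting the coordinates $t_i$. Call this action $\tau_0$.

If we keep only finitely many of the coordinates $t_i$, we obtain the sphere $Z$ with collars inserted along finitely many disjoint round $(n-1)$--spheres. This space is an $n$--sphere. Forgetting one more coordinate collapses one collar, which is a near-homeomorphism. By Brown's theorem, $X$ is an $n$--sphere and the equivariant projection $p\from X\to Z$ is a near-homeomorphism. So Lemma~\ref{lem:collapse} joins $\rho_0$ to a conjugate of $\tau_0$.

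Let $N_i=p^{-1}(\Lambda_i)$. For $j\ne i$, the connected set $\Lambda_i$ lies on one side of $\Lambda_j$, so $t_j$ is constant on $N_i$. It follows that $(z,t_i)$ identifies $N_i$ with $\Lambda_i\times[-1,1]$, and that $\diam N_i\to0$ in a product metric on $X$. The subset $U_i=\{|t_i|<1\}$ of $N_i$ is open in $X$.

Let $\sigma_s$, $s\in[0,1]$, be a path of actions of $H$ on $\Lambda$ from the boundary action to one in which a non-elementary subgroup $H'$ fixes a point. Choose coset representatives $g_i$, with $g_H=1$, and set $b(\gamma,i)=g_{\gamma i}^{-1}\gamma g_i\in H$. Define $\tau_s(\gamma)$ to be $\tau_0(\gamma)$ outside $\bigcup_iU_i$. On $N_i$ define it by
\[ \tau_s(\gamma)(g_i\lambda,t)=\Big(g_{\gamma i}\,\sigma_{s(1-|t|)}\big(b(\gamma,i)\big)\lambda,\ t\Big)\in N_{\gamma i},\qquad(\lambda,t)\in\Lambda\times[-1,1].\]
This formula agrees with $\tau_0(\gamma)$ when $|t|=1$ or $s=0$. The identity $b(\gamma\gamma',i)=b(\gamma,\gamma'i)\,b(\gamma',i)$ gives $\tau_s(\gamma\gamma')=\tau_s(\gamma)\tau_s(\gamma')$.

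Fix $\gamma$. Modifying $\tau_0(\gamma)$ in this way on only finitely many $N_i$ gives a continuous map $[0,1]\times X\to X$. Since $\diam N_{\gamma i}\to0$, these maps converge uniformly to $(s,x)\mapsto\tau_s(\gamma)x$. So $\tau_s$ is a continuous path of actions by homeomorphisms. Finally, $\tau_1(H)$ acts on $\Lambda\times\{0\}$ by $\sigma_1$, so $\tau_1(H')$ has a fixed point.
\end{proof}

Say that a cocompact lattice $\Gamma<\Isom(\bH^{n+1})$ \emph{has a flag} if there are totally geodesic subspaces $\Pi_3\subset\dots\subset\Pi_{n+1}=\bH^{n+1}$, with $\dim\Pi_j=j$, each acted on cocompactly by its stabilizer.

\begin{proposition}\label{prop:flag}
Let $\Gamma<\Isom(\bH^{n+1})$ be a cocompact lattice, with $n\ge2$. If $n\ge3$, assume that $\Gamma$ has a flag and that its quasiconvex subgroups are separable. Then some torsion-free subgroup of finite index has a boundary action that degenerates.
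\end{proposition}
\begin{proof}
The hypotheses pass to subgroups of finite index, so by Selberg's lemma we may assume that $\Gamma$ is torsion-free and preserves orientation. We induct on $n$. For $n=2$, Agol's theorem \cite{Agol} provides a fibered finite cover of $\bH^3/\Gamma$, and Example~\ref{ex:surgery} applies.

For $n\ge3$, put $\Pi=\Pi_n$ and $\Lambda=\partial\Pi$. Let $H_0$ be the subgroup preserving $\Pi$ and each of its sides. It is a cocompact lattice in $\Isom(\Pi)$. Only finitely many translates of $\Pi$ contain a given $\Pi_j$, so a finite-index subgroup of the stabilizer of $\Pi_j$ lies in $H_0$ when $j\le n$. Thus $H_0$ has a flag. Its quasiconvex subgroups are quasiconvex in $\Gamma$, and so they are separable. By induction, $H_0$ has a finite-index subgroup $H$ whose action on $\Lambda$ degenerates.

If $\gamma\Lambda$ meets $\Lambda$, then $\gamma\Pi$ comes within distance $1$ of $\Pi$. As $H$ acts cocompactly on $\Pi$, such elements $\gamma$ make up finitely many double cosets $H\gamma H$. Choose a representative of each one other than $H$. Since $H$ is separable, it lies in a finite-index subgroup $\Gamma'<\Gamma$ containing none of these representatives. Then $\gamma\Lambda\cap\Lambda=\emptyset$ for all $\gamma\in\Gamma'-H$, and Proposition~\ref{prop:promote} applies to $\Gamma'$.
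\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
We check the hypotheses of Proposition~\ref{prop:flag} for $n\ge3$.

An arithmetic lattice of simplest type is commensurable with the integral orthogonal group of a quadratic form over a totally real field. An example is $-\sqrt2\,x_0^2+x_1^2+\dots+x_{n+1}^2$ over $\bZ[\sqrt2]$. Diagonalize the form, with the negative coefficient first. The subforms in the variables $x_0,\dots,x_j$ then define a flag. Quasiconvex subgroups are separable by Bergeron--Haglund--Wise \cite{BHW}.

For a reflection group, let $\Pi_j$ be the spans of a nested sequence of faces of the fundamental polytope. Each $\Pi_j$ is the fixed set of a finite subgroup, whose centralizer acts cocompactly on it. Quasiconvex subgroups of hyperbolic Coxeter groups are separable by Haglund--Wise \cite{HW}.
\end{proof}

\end{document}
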